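\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\PP{\mathbb P}\def\Q{\mathbb Q}\def\D{\mathbb D}
\def\cL{\mathcal L}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\ve{\varepsilon}\def\s{\sigma}\def\g{\gamma}\def\om{\omega}\def\la{\lambda}\def\pd{\partial}
\def\<{\langle}\def\>{\rangle}
\def\mexy{\mu^{x,y}_\ve}\def\tmexy{\tilde\mu^{x,y}_\ve}
\def\bw{\mathbf w}

\begin{document}

\begin{center}
\LARGE\textbf{Small-time fluctuations for sub-Riemannian bridges on the cut locus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the bridge of a sub-Riemannian diffusion, in small time, between endpoints which may lie in the cut locus. The main result concerns a non-conjugate normal minimizer, which may also be abnormal of any corank. Under a condition which is automatic in step two, and for analytic operators with horizontal drift, we prove a dichotomy. Either the heat kernel is equivalent to $ct^{-N/2}e^{-d(x,y)^2/(2t)}$, for an explicit integer $N$, and the rescaled bridge converges, or the prefactor is smaller than every power of $t$. We also describe the fluctuations about conjugate and multiple strongly normal minimizers. Finally, we show that no limit theorem in the space of continuous paths can cover all minimizers. Along a Martinet geodesic, which may be strictly abnormal, the prefactor is $\exp\{-(4+o(1))/\sqrt{3t}\}$, and the rescaled bridge develops a jump of size $\sqrt3$ at a uniform random time.
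\end{abstract}

\section{Introduction}\label{INT}
Let $M$ be a connected $C^\infty$ manifold of dimension $d$, with a positive $C^\infty$ measure $\nu$. We are concerned with operators
$$
\cL=\frac12\sum_{\ell=1}^mX_\ell^2+X_0
$$
where $X_0,\dots,X_m$ are $C^\infty$ vector fields and the iterated brackets of $X_1,\dots,X_m$ span every tangent space. Write $p(t,x,y)$ for the Dirichlet heat kernel, and $\mexy$ for the law of the bridge of $\ve\cL$ from $x$ to $y$ in time $1$. We call the drift \emph{horizontal} if $X_0$ is a combination of $X_1,\dots,X_m$ with $C^\infty$ coefficients.

Let $H$ be the Cameron--Martin space of paths in $\R^m$, with $\|k\|^2=\int_0^1|\dot k_t|^2dt$. For $k\in H$, let $\phi_t(\cdot,k)$ be the flow of $\sum_\ell\dot k_t^\ell X_\ell$. Fix $x,y\in M$ and set $\Phi(k)=\phi_1(x,k)$. The sub-Riemannian distance is $d(x,y)=\inf\{\|k\|:\Phi(k)=y\}$. If the infimum is attained at $h$, then $\g_t=\phi_t(x,h)$ is a \emph{minimal path}, and $\g$ determines $h$. We embed $M$ in a Euclidean space and write $\tmexy$ for the law of $(\om-\g)/\sqrt\ve$ under $\mexy$.

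Set $d(x,A,y)=\inf_{z\in A}(d(x,z)+d(z,y))$ and $a=\sum_{\ell\ge1}X_\ell\otimes X_\ell$. Throughout, we assume one of the two global conditions used by Bailleul, Mesnager and Norris \cite{BMN}.
\begin{itemize}
\item[(G1)] $M=\R^d$, and $X_0,\dots,X_m$ and all their derivatives are bounded.
\item[(G2)] $\cL f=\frac12\operatorname{div}(a\nabla f)+a(\beta,\nabla f)$ for a $C^\infty$ $1$-form $\beta$. Moreover, either $d(x,y)<d(x,\infty)+d(y,\infty)$, or else $a(\beta,\beta)$ is bounded and $d(x,M\setminus D,y)>d(x,y)$ for some relatively compact open set $D$.
\end{itemize}
Under (G2) the drift is horizontal. The main theorem of \cite{BMN} states that, outside the cut locus, $p(t,x,y)\sim ct^{-d/2}e^{-d(x,y)^2/(2t)}$ and $\tmexy$ has a Gaussian limit. To be outside the cut locus means that the minimal path is unique, is not abnormal, and is not conjugate. We examine what happens when each of these conditions fails, beginning with the second.

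Let $\g$ be minimal, with control $h$. Write $\phi_t=\phi_t(\cdot,h)$ and consider near $x$ the vector fields
$$
Y_\ell(t)=\phi_t^*X_\ell,\qquad \ell=0,\dots,m,\quad t\in[0,1].
$$
The \emph{corank} $\kappa$ is the codimension of the image of $\Phi'(h)$. The path $\g$ is \emph{regular} if $\kappa=0$ and \emph{abnormal} otherwise. It is a \emph{Goh path} if the vectors $Y_i(t)(x)$ and $[Y_i(t),Y_j(t)](x)$, for $i,j\ge1$ and $t\in[0,1]$, fail to span $T_xM$. It is \emph{normal} if, for some $\la_0\in T_x^*M$,
\begin{equation}\label{NOR}
\dot h^\ell_t=\<\la_0,Y_\ell(t)(x)\>,\qquad\ell=1,\dots,m.
\end{equation}
In that case $\g$ is the projection of a bicharacteristic $(\la_t)$, the control $h$ is smooth, and we define
$$
q(k)=\|k\|^2-\<\la_1,\Phi''(h)(k,k)\>,\qquad k\in K=\ker\Phi'(h).
$$
A minimal path which is not Goh is normal \cite[Chapter 12]{ABB}. Here is a first form of our result.

\begin{theorem}\label{ONE}
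Suppose that there is a unique minimal path $\g$ from $x$ to $y$, and that it is not a Goh path. Suppose that $q(k)>0$ for all non-zero $k\in K$ such that $\Phi''(h)(k,k)\in\operatorname{im}\Phi'(h)$. Then, for some $c\in(0,\infty)$,
$$
p(t,x,y)\sim c\,t^{-(d+\kappa)/2}e^{-d(x,y)^2/(2t)}\qquad\text{as }t\to0,
$$
and $\tmexy$ converges weakly as $\ve\to0$.
\end{theorem}

When $\kappa=0$, the condition on $q$ is the usual non-conjugacy \cite[Th\'eor\`eme 1.18]{BA}, so this contains the theorem of \cite{BMN}. In general, the limit is obtained from a Gaussian process by conditioning $\kappa$ quadratic functionals to vanish and weighting by the exponential of another. A structure of step two has no Goh paths.

To include Goh paths we need a finer scaling. Give $Y_\ell(t)$ the weight $|\ell|$, where $|\ell|=1$ for $\ell\ge1$ and $|0|=2$. Let $F^j\subseteq T_xM$ be spanned by the values at $x$ of these fields and their iterated brackets, of total weight at most $j$. \emph{Different times may appear in the same bracket.} Thus $F^1$ has codimension $\kappa$. Set
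$$
w_i=\min\{j:\dim F^j\ge i\},\qquad N=w_1+\dots+w_d,\qquad\delta_\s u=(\s^{w_1}u_1,\dots,\s^{w_d}u_d).
$$
By Lemma \ref{CHART}, there is a chart $\theta$ centred at $x$ in which the limits
$$
\hat Y_\ell(t,u)=\lim_{\s\to0}\s^{|\ell|}\delta_\s^{-1}Y_\ell(t,\delta_\s u)
$$
exist. Let $B$ be a Brownian motion in $\R^m$, and let $\pi$ be the projection onto the coordinates of weight $1$. For $\g$ normal, the \emph{model} along $\g$ is given by
\begin{align*}
dZ_t&=\sum_{\ell=1}^m\hat Y_\ell(t,Z_t)\circ dB_t^\ell+\hat Y_0(t,Z_t)dt,\qquad Z_0=0,\\
S&=\sum_{\ell=1}^m\int_0^1\<\la_0,\nabla Y_\ell(t,0)\pi Z_t\>\circ dB^\ell_t+\int_0^1\<\la_0,Y_0(t,0)\>dt.
\end{align*}
Let $\hat\Phi(k)$ be the value at time $1$ of the solution to $\dot u_t=\sum_{\ell\ge1}\hat Y_\ell(t,u_t)\dot k_t^\ell$ with $u_0=0$. Then $\cC=\hat\Phi^{-1}(0)$ is a cone in $K$. We say that $\g$ is \emph{non-conjugate} if $q>0$ on $\cC\setminus\{0\}$.

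We say that the model is \emph{non-degenerate} if the inverse of the Malliavin matrix of $Z_1$ has moments of all orders. Then $Z_1$ has a smooth density, whose value at $0$ we denote by $\hat p$. Disintegration at $Z_1=0$ gives a measure $\hat\PP=\delta_0(Z_1)\PP$ for $(Z,S)$, of total mass $\hat p$. Finally, let $\varrho$ be the density of $\nu$ at $y$ in the chart $\theta\circ\phi_1^{-1}$, and set
$$
\Sigma_\ve(\om)_t=\delta_{\sqrt\ve}^{-1}\,\theta(\phi_t^{-1}(\om_t))
$$
for $\om$ near $\g$, extending $\Sigma_\ve$ arbitrarily to other paths. Our main result is the following.

\begin{theorem}\label{MAIN}
Suppose that there is a unique minimal path $\g$ from $x$ to $y$, that $\g$ is normal and non-conjugate, and that its model is non-degenerate.
\begin{itemize}
\item[{\rm(i)}] If $\hat p>0$, then $c=\varrho^{-1}\int e^Sd\hat\PP$ is positive and finite, and
$$
p(t,x,y)\sim c\,t^{-N/2}e^{-d(x,y)^2/(2t)}\qquad\text{as }t\to0.
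$$
The law of $\Sigma_\ve(\om)$ under $\mexy$ converges weakly on $C([0,1],\R^d)$ to the law of $Z$ under the probability measure proportional to $e^S\hat\PP$. In particular, $\tmexy$ converges to the law of $((\phi_t\circ\theta^{-1})'(0)\pi Z_t)_{t\in[0,1]}$ under this measure.
\item[{\rm(ii)}] If $\hat p=0$, then $p(t,x,y)=O(t^ne^{-d(x,y)^2/(2t)})$ for every $n$.
\end{itemize}
\end{theorem}

The conditions on the model can be checked as follows. A zero of a map is \emph{regular} if the derivative there is onto.

\begin{proposition}\label{MOD}
Let $\g$ be a normal minimal path.
\begin{itemize}
\item[{\rm(a)}] The model is non-degenerate if $\g$ is not a Goh path. It is also non-degenerate if the drift is horizontal and either $X_1,\dots,X_m$ are real-analytic or $x=y$.
\item[{\rm(b)}] For a non-degenerate model, $\hat p>0$ whenever $\hat\Phi$ has a regular zero. There is such a zero if $\g$ is not a Goh path, and also if $x=y$ and the drift is horizontal.
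\end{itemize}
\end{proposition}

If $\g$ is not Goh, then $F^2=T_xM$, so $N=d+\kappa$ and $\cC$ is the cone appearing in Theorem \ref{ONE}. That theorem is therefore a special case. For $x=y$ we have $\la_0=0$, and we recover Habermann's limit theorem for loops \cite{H}, for horizontal drift.

A sufficiently short arc of any normal geodesic is uniquely minimal. It is also non-conjugate, since $\la_0$ is proportional to its length. So the dichotomy applies to all such arcs in an analytic manifold, when the drift is horizontal. It applies also to horizontal line segments of any length in any Carnot group, for which $q(k)=\|k\|^2$. For a simple example, take $X_1=\pd_1+u_2^n\pd_3$, $X_2=\pd_2$ and $\g_t=(t,0,0)$ in $\R^3$. Then $N=n+2$ and $S=0$. For odd $n$ we are in case (i), and the second coordinate of the limit is a Brownian bridge $b$ conditioned on $\int_0^1b_t^ndt=0$. For even $n$ we are in case (ii).

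We turn to conjugate and multiple minimizers. A normal path is \emph{strongly normal} if none of its subarcs is abnormal. Suppose that $x\ne y$ and that all minimal paths from $x$ to $y$ are strongly normal. Their midpoints then have a compact neighbourhood $\Gamma$ such that $(x,z)$ and $(z,y)$ are outside the cut locus for $z\in\Gamma$, see \cite{BBN,NS}. Let $\g^z$ be the concatenation of the two minimal paths, each run in time $1/2$. Let $\mu^z$ be the law of the corresponding concatenation of the two independent Gaussian limits, each divided by $\sqrt2$. Set $E(z)=d(x,z)^2+d(z,y)^2$.

\begin{theorem}\label{CONJ}
In this situation, if $\ve_n\to0$ and $z_n\to z$ in $\Gamma$, then the law of $(\om-\g^{z_n})/\sqrt{\ve_n}$ under $\mu^{x,y}_{\ve_n}$, given $\om_{1/2}=z_n$, converges weakly to $\mu^z$.

Suppose further that the minimal path $\g$ is unique. Then $\tmexy$ is tight as $\ve\to0$ if and only if $\g$ is non-conjugate. If $E=E(\g_{1/2})+v_1^{2n}+v_2^2+\dots+v_d^2$ in some chart $v$ centred at $\g_{1/2}$, with $n\ge2$, then $\ve^{-1/(2n)}(\om-\g)$ converges in law to $\zeta\,\pd\g^z/\pd v_1|_{v=0}$, where $\zeta$ has density proportional to $\exp(-\zeta^{2n})$.
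\end{theorem}

One might now hope that the fluctuations about every unique minimal path converge, after some rescaling. Our last result shows that this is false. Consider on $\R^3$ the Martinet structure
\begin{equation}\label{MART}
X_1=(1+\alpha u_2)\pd_1+u_2^2\pd_3,\qquad X_2=\pd_2,\qquad X_0=0,
\end{equation}
with $x=0$, $y=(1,0,0)$ and $\g_t=(t,0,0)$. For $\alpha=0$, the path $\g$ is the unique minimal path and falls under Theorem \ref{MAIN}(ii). For $\alpha\ne0$ it is not normal, but Liu and Sussmann \cite{LS} showed that it remains uniquely minimal when $|\alpha|$ is small.

\begin{theorem}\label{JUMP}
For the structure \eqref{MART}, suppose that $\g$ is the unique minimal path. Then
$$
\log p(t,x,y)=-\frac1{2t}-\frac{4+o(1)}{\sqrt{3t}}\qquad\text{as }t\to0.
$$
Let $U$ be the time at which the second coordinate of $\om$ is largest in absolute value, and let $\varsigma$ be its sign at that time. Set $\xi_t=4(t-U)/\sqrt{3\ve}$ and define $R$ by
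$$
\frac{\om_t-\g_t}{\sqrt\ve}=\left(\sqrt3\Big(t-\frac{1+\tanh\xi_t}2\Big),\ \frac{\sqrt3\,\varsigma}{2\cosh\xi_t},\ 0\right)+R_t.
$$
Then, under $\mexy$, the pair $(U,R)$ converges in law on $[0,1]\times C([0,1],\R^3)$ to $(V,(b^0,0,0))$, where $V$ is uniform on $[0,1]$ and $b^0$ is an independent standard Brownian bridge.
\end{theorem}

Thus the first coordinate has the discontinuous limit $b^0_t+\sqrt3(t-1_{\{t\ge V\}})$, in the sense of finite-dimensional distributions. No scalar normalization of $\om-\g$ has a non-zero limit on the space of continuous paths.

The heat kernel expansion outside the cut locus is due to Ben Arous \cite{BA}. On the cut locus, Molchanov's midpoint method \cite{Mo} was developed by Barilari, Boscain and Neel \cite{BBN} and by Neel and Sacchelli \cite{NS}, who also found the law of large numbers for the bridge. These works assume strong normality. Theorem \ref{CONJ} adds the fluctuations to their analysis. Inahama and Taniguchi \cite{IT} obtained expansions on the cut locus by Malliavin calculus and rough paths, also for regular minimizers. Along non-constant abnormal minimizers, the sharp results known to us rely on explicit formulas in step-two groups. In particular, Li, Mao and Zhang \cite{LMZ} treated the free group with three generators, where $d=6$ and $\kappa=1$, and their exponent $7/2$ agrees with Theorem \ref{ONE}. The alternative between polynomial and faster decay, and its relation to regular zeros, were discovered on the diagonal by Ben Arous and L\'eandre \cite{BAL}. Graded approximation along a trajectory comes from control theory \cite{BS}.

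We do not treat conjugate abnormal paths, nor strictly abnormal paths other than those of Theorem \ref{JUMP}. In that theorem we do not find an equivalent for the heat kernel itself.

Section \ref{NIL} constructs the model and proves Proposition \ref{MOD}. Section \ref{LAP} proves Theorem \ref{MAIN} under (G1). Section \ref{LOC} passes to (G2) and deduces Theorem \ref{CONJ}. Section \ref{MAR}, which is independent of the others, proves Theorem \ref{JUMP}.

\section{Nilpotent approximation along a geodesic}\label{NIL}
For a multi-index $\alpha$, write $w(\alpha)=\sum_i\alpha_iw_i$. The following lemma is a form of the adapted chart construction of \cite{BS}.

\begin{lemma}\label{CHART}
There is a chart $\theta$ centred at $x$ in which $\pd^\alpha Y_\ell^i(t,0)=0$ for all $t$, whenever $w(\alpha)<w_i-|\ell|$.
\end{lemma}
\begin{proof}
Choose brackets $V_i$ of weight $w_i$ whose values at $x$ form a basis adapted to the flag $(F^j)$. Set $\theta^{-1}(u)=e^{u_1V_1}\circ\dots\circ e^{u_dV_d}(x)$. Then $\pd^\alpha(f\circ\theta^{-1})(0)=V^\alpha f(x)$, where $V^\alpha=V_d^{\alpha_d}\cdots V_1^{\alpha_1}$.

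We claim that, for any product $P$ of brackets, of total weight at most $n$, the functional $f\mapsto Pf(x)$ is a combination of the functionals $V^\alpha f(x)$ with $w(\alpha)\le n$. Use induction on the number of factors. Exchanging two adjacent factors changes $P$ by a shorter product of the same weight, so the order is immaterial. A factor of weight $j$ is a combination of the $V_i$ with $w_i\le j$, plus a combination of brackets of weight at most $j$ which vanishes at $x$. The latter contributes nothing when moved to the left. This proves the claim. Apply it to $P=V^\alpha Y_\ell(t)$ and $f=\theta^i$.
\end{proof}

We work in such a chart from now on. The fields
$$
Y^\s_\ell(t,u)=\s^{|\ell|}\delta_\s^{-1}Y_\ell(t,\delta_\s u)
$$
extend smoothly to $\s=0$. The $i$th component of $\hat Y_\ell=Y_\ell^0$ is a polynomial in $u$, homogeneous of weight $w_i-|\ell|$. The model equation is therefore triangular, and $Z^i_t$ is a finite sum of iterated integrals of weight $w_i$. The process $Z$, its Jacobian $J$ and $J^{-1}$ have moments of all orders.

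Passing to the limit $\s\to0$ commutes with brackets. If $V$ is a bracket of weight $j$, then $\hat V(0)$ is the component of weight $j$ of $V(0)$. Hence the $\hat Y_\ell(t)$ and their brackets span $\R^d$ at $0$. If the drift is horizontal, then $Y_0^\s=O(\s)$, so $\hat Y_0=0$.

\begin{proof}[Proof of Proposition \ref{MOD}]
(a) For a unit covector $\xi$ and a polynomial vector field $V$ depending smoothly on $t$, set $y^V_t=\<\xi,J_t^{-1}V(t,Z_t)\>$. By the standard criterion \cite{N}, it suffices to show that the event
$$
\sum_{\ell\ge1}\int_0^1(y_t^{\hat Y_\ell})^2dt\le r
$$
has probability $O(r^n)$ for all $n$ as $r\to0$, uniformly in $\xi$. We work on this event. Call a quantity \emph{small} if it is bounded by a fixed positive power of $r$, outside an event whose probability is of that order. Norris' lemma \cite{N} states that, if a semimartingale is small in $L^2[0,1]$, then so are its drift and diffusion coefficients, subject to moment bounds which hold here. By It\^o's formula, if $y^V$ is small, then so is $y^{[\hat Y_\ell,V]}$ for $\ell\ge1$. When $\hat Y_0=0$, so is $y^{\pd_tV}$.

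Suppose that $\g$ is not Goh. Split $\xi=(\xi',\xi'')$ into its parts of weights $1$ and $2$. The field $[\hat Y_i,\hat Y_j](t)$ is constant in $u$ and is fixed by $J_t^{-1}$, so
$$
y^{[\hat Y_i,\hat Y_j]}_t=\<\xi'',[\hat Y_i,\hat Y_j](t)\>.
$$
These fields span the subspace of weight $2$ as $i,j,t$ vary, so $\xi''$ is small. Next, $y_t^{\hat Y_\ell}-\<\xi',\hat Y_\ell(t,0)\>$ is bounded by $|\xi''|$ times a random variable with all moments. Hence $\xi'$ is small too, which contradicts $|\xi|=1$.

In the other two cases, $\hat Y_0=0$ and the coefficients of $\hat Y_\ell(t)$ are analytic in $t$. So the fields $\hat Y_\ell(t)$, $t\in[0,1]$, have the same span as the fields $\pd_t^n\hat Y_\ell(0)$, $n\ge0$. By Leibniz' rule, finitely many fields $V$, obtained from the $\hat Y_\ell$ by the operations $\pd_t$ and $[\hat Y_j,\cdot\,]$, then span $\R^d$ at $(t,u)=(0,0)$. Each $y^V$ is small in $L^2$ and has a H\"older norm with all moments. So each $y_0^V=\<\xi,V(0,0)\>$ is small, which is again a contradiction.

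(b) Let $k$ be a regular zero of $\hat\Phi$. Choose a finite-dimensional subspace $H_0\subset H$ containing $k$ on which $\hat\Phi'(k)$ is onto. Write $B=v+B^\perp$, where $v$ is standard Gaussian in $H_0$ and independent of $B^\perp$. Given $B^\perp$, the map $v\mapsto Z^i_1$ is a polynomial of degree at most $w_i$, whose part of degree $w_i$ is $\hat\Phi^i(v)$. So $\delta_r^{-1}Z_1(B^\perp+rv)\to\hat\Phi(v)$ locally in $C^1$ as $r\to\infty$. Regular zeros persist under such perturbations, so $v\mapsto Z_1(B^\perp+v)$ has one, almost surely. Therefore
$$
\liminf_{\rho\to0}\rho^{-d}\,\PP(|Z_1|<\rho\mid B^\perp)>0,
$$
and $\hat p>0$ by Fatou's lemma.

Suppose that $\g$ is not Goh. Choose a basis $v_a=[\hat Y_{i_a},\hat Y_{j_a}](t_a)$, $a=1,\dots,\kappa$, of the subspace of weight $2$. Let $k_a^\pm$ run around fixed closed loops of area $\pm1$ in the $(i_a,j_a)$-plane, during disjoint time intervals which shrink to $t_a$. Let $e$ range over a space of smooth controls on which the linear map $\pi\hat\Phi$ is an isomorphism. As the intervals shrink, we have convergence of quadratic polynomials in $(e,s^+,s^-)$,
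$$
\hat\Phi\Big(e+\sum_a(s_a^+k_a^++s_a^-k_a^-)\Big)\to\hat\Phi(e)+\sum_a\big((s_a^+)^2-(s_a^-)^2\big)v_a.
$$
The limit has a regular zero at $e=0$, $s_a^\pm=1$. Hence $\hat\Phi$ has one.

If $x=y$ and the drift is horizontal, then $\hat Y_1,\dots,\hat Y_m$ are independent of $t$ and bracket-generating. So there is a control at which $\hat\Phi$ is a submersion. This control followed by its reversal gives a regular zero.
\end{proof}

\section{Laplace's method with a degenerate constraint}\label{LAP}
We prove Theorem \ref{MAIN} under (G1). The outline is that of \cite{BA,BMN}, with the graded rescaling used for loops in \cite{H}. The main new point is Lemma \ref{KEY}.

After shrinking its domain, extend $\theta$ to a diffeomorphism of $\R^d$ which is affine outside a compact set. The fields $Y_\ell$ are then bounded, with all their derivatives. Set $\s=\sqrt\ve$ and
$$
A_\ell^\s(t,u)=\s^{-1}\<\la_0,Y_\ell(t,\delta_\s u)-Y_\ell(t,0)\>\quad(\ell\ge1),\qquad A_0^\s(t,u)=\<\la_0,Y_0(t,\delta_\s u)\>.
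$$
These functions are also smooth up to $\s=0$.

We use geometric rough paths $\bw$ over $\R^m$, in the $5/2$-variation topology \cite{FV}. For $\s\ge0$ and $\tau\in[0,1]$, let $Z(\s,\tau,\bw)$ and $S(\s,\tau,\bw)$ be the values at time $1$ of the solution, started from $0$, to
\begin{equation}\label{RDE}
d(Z_t,S_t)=\sum_{\ell=1}^m(Y^\s_\ell,A^\s_\ell)(t,Z_t)\,d\bw_t^\ell+\tau\,(Y_0^\s,A_0^\s)(t,Z_t)\,dt.
\end{equation}
There is no explosion, since the coefficients are bounded for $\s>0$ and triangular for $\s=0$. So, by the continuity theorem for rough differential equations, $Z$ and $S$ are jointly continuous in $(\s,\tau,\bw)$. For $r\ge1$, we have the scaling relations
\begin{equation}\label{SCA}
Z(\s,1,\bw)=\delta_rZ(r\s,r^{-2},r^{-1}\bw),\qquad S(\s,1,\bw)=r^2S(r\s,r^{-2},r^{-1}\bw).
\end{equation}
For $\s>0$, writing $\<h,w\>=\int_0^1\dot h_t\cdot dw_t$, we obtain from \eqref{NOR} that
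\begin{equation}\label{SID}
S(\s,\tau,\bw)=\s^{-2}\<\la_0,\delta_\s Z(\s,\tau,\bw)\>-\s^{-1}\<h,w\>.
\end{equation}
For $k\in H$, the chain rule gives
\begin{equation}\label{END}
\delta_\s Z(\s,0,k)=\theta\circ\phi_1^{-1}(\Phi(h+\s k)).
\end{equation}
Also $Z(0,0,k)=\hat\Phi(k)$. On letting $\s\to0$ in \eqref{SID}, we see that $q(k)=\|k\|^2-2S(0,0,k)$ for $k\in K$.

Now take $\tau=1$ and let $\bw$ be the Stratonovich lift $\mathbf B$ of $B$. Write $(Z^\s_t)$ for the resulting process and $S^\s$ for the terminal value of $S$. For $\s=0$, this is the model. Write $\|\cdot\|_{n,p}$ for the norms of the Sobolev spaces $\D^{n,p}$ on Wiener space.

\begin{lemma}\label{REG}
The maps $\s\mapsto Z_t^\s$ and $\s\mapsto S^\s$ are $C^\infty$ from $[0,1]$ to each $\D^{n,p}$. Uniformly in $\s\in[0,1]$, we have $\|Z_t^\s-Z^\s_s\|_{n,p}\le C_{n,p}|t-s|^{1/2}$, and the inverse of the Malliavin matrix $C^\s$ of $Z_1^\s$ is bounded in every $L^p$.
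\end{lemma}
\begin{proof}
The pair $(\delta_\s Z^\s,\s^2S^\s)$ solves a stochastic differential equation whose coefficients are smooth in $\s$ and bounded with all derivatives. So it is $C^\infty$ in $\s$ in every $\D^{n,p}$, and its derivatives in $\s$ satisfy the stated bound on increments. Since $(Z^\s,S^\s)$ converges almost surely as $\s\to0$, the Taylor coefficients at $\s=0$ vanish below the orders $w_i$ and $2$ respectively. Taylor's formula with integral remainder gives the first two assertions.

Next, for every $p$, there are constants $C$ and $n$ such that
\begin{equation}\label{POLY}
\|(C^\s)^{-1}\|_p\le C\s^{-n},\qquad\s\in(0,1].
\end{equation}
Indeed, $\phi_t\circ\theta^{-1}(\delta_\s Z^\s_t)$ is the diffusion of $\ve\cL$ driven by $B+h/\s$. Its reduced Malliavin matrix increases with time, so it is enough to consider time $\s^2$. On $[0,\s^2]$, the shift $h/\s$ has bounded Cameron--Martin norm. So \eqref{POLY} follows from Girsanov's theorem and the estimate of Kusuoka and Stroock \cite{KS}, by which the inverse Malliavin matrix of the unshifted diffusion grows at most polynomially in $L^p$ as time tends to $0$.

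We conclude by a comparison, as in \cite{BMN}. We have $C^\s-C^0=O(\s)$ in every $L^p$, and $(C^0)^{-1}$ has all moments. So the event $|C^\s-C^0|\,|(C^0)^{-1}|>1/2$ has probability $O(\s^n)$ for all $n$. On this event, use \eqref{POLY} and the Cauchy--Schwarz inequality. Off this event, $|(C^\s)^{-1}|\le2|(C^0)^{-1}|$.
\end{proof}

The form $q$ need not be positive on $K$, so $e^{S^\s}$ need not have bounded mean. We show that it does once the rescaled endpoint is confined. The use of Gaussian isoperimetry together with rough paths follows an idea of Friz and Oberhauser \cite{FO}.

\begin{lemma}\label{KEY}
There exists $p>1$ such that $\sup_{\s\in[0,1]}\E\big(e^{pS^\s}1_{\{|Z_1^\s|\le1\}}\big)<\infty$.
\end{lemma}
\begin{proof}
We use two facts from \cite[Chapters 9 and 15]{FV}. For almost all $w$, we have $\mathbf B(w+k)=T_k\mathbf B(w)$ for all $k\in H$, where $T_k$ is translation of rough paths. Moreover, $T_k\bw$ is jointly continuous in $\bw$ and in $k$, for the $3/2$-variation norm on $k$. Weakly convergent sequences in $H$ converge in this norm.

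Choose a set $\cG$ of such paths $w$, of probability at least $1/2$, on which $\mathbf B$ is bounded. Set $\cG_r=\cG+\{k\in H:\|k\|\le r\}$. By Borell's inequality \cite{L}, the complement of $\cG_r$ has probability at most $e^{-r^2/2}$. It therefore suffices to find $\vartheta<1$ such that, for all large $r$ and all $\s\in[0,1]$,
$$
S^\s\le\vartheta r^2/2\qquad\text{on }\cG_r\cap\{|Z^\s_1|\le1\}.
$$
Suppose that there is no such $\vartheta$. Then there are $r_n\to\infty$, $\s_n\in[0,1]$ and $w_n=g_n+r_nk_n$, with $g_n\in\cG$ and $\|k_n\|\le1$, such that
$$
|Z_1^{\s_n}(w_n)|\le1,\qquad\liminf_nr_n^{-2}S^{\s_n}(w_n)\ge1/2.
$$
Along a subsequence, $k_n\to k$ weakly and $r_n\s_n\to\rho\in[0,\infty]$.

If $\rho=\infty$, then \eqref{SID} and the smoothness of $h$ give $S^{\s_n}(w_n)\le Cr_n/\s_n=o(r_n^2)$, a contradiction.

Suppose that $\rho<\infty$. We have $r_n^{-1}\mathbf B(w_n)=T_{k_n}(r_n^{-1}\mathbf B(g_n))\to k$. By \eqref{SCA} and continuity,
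$$
Z(\rho,0,k)=0,\qquad 2S(\rho,0,k)\ge1\ge\|k\|^2.
$$
In particular, $k\ne0$. If $\rho=0$, then $k\in\cC$ and $q(k)\le0$, contrary to non-conjugacy. If $\rho>0$, then $\Phi(h+\rho k)=y$ by \eqref{END}, while \eqref{SID} gives
$$
\|h+\rho k\|^2=\|h\|^2+\rho^2\big(\|k\|^2-2S(\rho,0,k)\big)\le\|h\|^2.
$$
This contradicts the uniqueness of the minimal path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN} under {\rm(G1)}]
By Lemma \ref{REG} and Malliavin's integration by parts formula, for all $p>1$ and $\Psi\in\D^{d+1,p}$,
\begin{equation}\label{IBP}
\big|\E\big(\Psi e^{i\<\xi,Z_1^\s\>}\big)\big|\le C_p\|\Psi\|_{d+1,p}(1+|\xi|)^{-d-1},
\end{equation}
uniformly in $\s\in[0,1]$. So the measure $\E(\Psi;Z_1^\s\in dz)$ has a continuous density. We denote its value at $0$ by $\E(\Psi\delta_0(Z_1^\s))$.

Fix a smooth function $\chi:\R^d\to[0,1]$, supported in the unit ball, with $\chi(0)=1$. Let $G$ be a smooth cylindrical function on paths, whose derivatives have polynomial growth. Set
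$$
\Psi^\s=G(Z^\s)e^{S^\s}\chi(Z_1^\s).
$$
Replacing $B$ by $B+h/\s$ transforms $\Sigma_\ve(\om)$, for the unconditioned diffusion $\om$, into $Z^\s$. The Cameron--Martin density is $\exp\{-\|h\|^2/(2\ve)-\<h,B\>/\s\}$. We rewrite it using \eqref{SID} and compare the continuous densities of the endpoint at $0$, to obtain
\begin{equation}\label{FORM}
\varrho\,\ve^{N/2}e^{d(x,y)^2/(2\ve)}p(\ve,x,y)\int G(\Sigma_\ve(\om))\,\mexy(d\om)=\E\big(\Psi^\s\delta_0(Z_1^\s)\big).
\end{equation}

By Lemmas \ref{REG} and \ref{KEY} and H\"older's inequality, $\Psi^\s$ is bounded in $\D^{d+1,p}$ for some $p>1$. Also $(\Psi^\s,Z_1^\s)\to(\Psi^0,Z_1)$ almost surely. So the Fourier transforms in \eqref{IBP} converge, under a common integrable bound. By Fourier inversion, the right side of \eqref{FORM} converges to
$$
\E\big(\Psi^0\delta_0(Z_1)\big)=\int G(Z)e^S\,d\hat\PP.
$$
The last equality, and the finiteness of the integral, follow by smoothly truncating $S$ and passing to the limit in $\D^{d+1,p}$.

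Suppose that $\hat p>0$. The choice $G=1$ gives the asymptotics of the heat kernel, and general $G$ gives convergence of the finite-dimensional distributions. For $G(v)=|v_t-v_s|^4$, Lemma \ref{REG} gives $\|\Psi^\s\|_{d+1,p}\le C|t-s|^2$. So \eqref{IBP}, \eqref{FORM} and Kolmogorov's criterion give tightness. The statement about $\tmexy$ follows because
$$
\s^{-1}\big(\phi_t\circ\theta^{-1}(\delta_\s u)-\g_t\big)\to(\phi_t\circ\theta^{-1})'(0)\pi u
$$
uniformly in $t$ and locally uniformly in $u$.

Suppose that $\hat p=0$. Then $\E(\Psi\delta_0(Z_1))=0$ for bounded smooth $\Psi$, and hence by density for all $\Psi\in\D^\infty$. By Lemma \ref{REG} and Watanabe's theorem \cite{W}, the function $\E(\delta_0(Z_1^\s))$ has an asymptotic expansion in powers of $\s$. Each coefficient is a finite sum of terms $\E(\Psi\,\pd^\alpha\delta_0(Z_1))$ with $\Psi\in\D^\infty$. These all vanish, after integration by parts. Finally, for $p>1$ close to $1$, H\"older's inequality gives
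$$
\E\big(e^{S^\s}\chi(Z_1^\s)\delta_0(Z_1^\s)\big)\le\E\big(e^{pS^\s}\chi(Z_1^\s)\delta_0(Z_1^\s)\big)^{1/p}\,\E\big(\delta_0(Z_1^\s)\big)^{1-1/p}.
$$
The first factor is bounded, as above, and the second is $O(\s^n)$ for all $n$. Now use \eqref{FORM}.
\end{proof}

\section{Localization and conjugate points}\label{LOC}
For a closed set $A$, let $p(t,x,A,y)$ be the contribution to $p(t,x,y)$ from paths which meet $A$. For operators of the form in (G2), Bailleul and Norris \cite[Theorem 1.1]{BN} proved that
\begin{equation}\label{BNB}
\limsup_{t\to0}2t\log p(t,x,A,y)\le
\begin{cases}
-(d(x,A)+d(y,A))^2&\text{if $M\setminus A$ is relatively compact},\\
-d(x,A,y)^2&\text{if $a(\beta,\beta)$ is bounded},
\end{cases}
\end{equation}
uniformly for $x,y$ in compact subsets of $M\setminus A$.

\begin{proof}[Proof of Theorem \ref{MAIN} under {\rm(G2)}]
Call a contribution to the heat kernel negligible if it is $O(e^{-(d(x,y)^2+\eta)/(2t)})$ for some $\eta>0$. In either case of (G2), there is a relatively compact domain $D$ containing $\g$ such that $d(x,M\setminus D,y)>d(x,y)$ and, by \eqref{BNB}, the paths leaving $D$ are negligible. Let $U\subseteq D$ be any open neighbourhood of $\g$. Uniqueness and weak compactness give $d(x,M\setminus U,y)>d(x,y)$. On the manifold $D$, the function $a(\beta,\beta)$ is bounded. So the second bound in \eqref{BNB} shows that the paths leaving $U$ are negligible.

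The path $\g$ is a point or an embedded arc, so it lies in a chart. We use the extension constructed in \cite[Section 4]{BMN}. Multiply the fields $X_\ell$ by a cut-off with values in $[0,1]$, equal to $1$ on a small neighbourhood $U$ of $\g$. Make it positive but so small, near the boundary of a larger neighbourhood $U_1$, that this boundary is at distance greater than $d(x,y)$ from $x$. Add $d$ fields which vanish on $U_1$ and restore the bracket condition elsewhere.

This gives an operator $\bar\cL$ on $\R^d$ which satisfies (G1), agrees with $\cL$ on $U$, and has $\g$ as its unique minimal path. The added fields leave the model unchanged, and add to $q$ only the squared norm of their controls. So Section \ref{LAP} applies to $\bar\cL$.

The two diffusions agree until they leave $U$. In case (i), the bridge of $\bar\cL$ stays in $U$ with probability tending to $1$, so both conclusions pass to the process killed outside $U$, and then to $\cL$. In case (ii), the killed heat kernel is bounded by that of $\bar\cL$, which suffices.
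\end{proof}

\begin{proof}[Proof of Theorem \ref{CONJ}]
We first check that, outside the cut locus, Theorem \ref{MAIN} holds along sequences $\ve_n\to0$ and $(x_n,y_n)\to(x,y)$. The cut locus is closed, and on its complement $h$ and $\la_0$ depend smoothly on the endpoints \cite{BA}. Let the endpoints $(x',y')$ range over a compact neighbourhood of $(x,y)$ in this complement. All the weights equal $1$, so under (G1) we may take $\theta(u)=u-x'$. The coefficients of \eqref{RDE} are then smooth in $(x',y')$, and the bounds of Lemma \ref{REG} are uniform. In the proof of Lemma \ref{KEY}, let the endpoints depend on $n$ and pass to a convergent subsequence. The limiting pair is outside the cut locus, so the same contradictions arise. The passage to the limit in \eqref{FORM} is unchanged. Under (G2), the bounds \eqref{BNB} are uniform, and a single operator $\bar\cL$ serves for all nearby pairs.

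Now return to the situation of the theorem. By the triangle inequality, (G2) for $(x,y)$ implies (G2) for $(x,z)$ and $(z,y)$ when $z$ is near a midpoint. Given $\om_{1/2}=z$, the two halves of $\om$ are independent, with laws $\mu^{x,z}_{\ve/2}$ and $\mu^{z,y}_{\ve/2}$. The first assertion follows.

We use two known facts \cite{BBN,NS}. First, $\om_{1/2}\in\Gamma$ with probability tending to $1$, and its density on $\Gamma$ is proportional to $(c(z)+o(1))e^{-E(z)/\ve}$, uniformly in $z$, with $c$ continuous and positive. Second, the Hessian of $E$ at $\g_{1/2}$ is degenerate exactly when $\g$ is conjugate. In the degenerate case, Fatou's lemma gives
$$
\ve^{-d/2}\int_\Gamma e^{-(E(z)-E(\g_{1/2}))/\ve}\,\nu(dz)\to\infty.
$$
So every ball of radius $O(\sqrt\ve)$ has probability tending to $0$, and tightness fails. In the non-degenerate case, Theorem \ref{ONE} applies.

For the given normal form, $\ve^{-1/(2n)}v(\om_{1/2})\to(\zeta,0,\dots,0)$ in law. The path $\g^z$ is smooth in $z$ and, by the first assertion, $\om-\g^{\om_{1/2}}$ is of order $\sqrt\ve$ in probability. This proves the last statement.
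\end{proof}

\section{The bridge along a Martinet geodesic}\label{MAR}
We prove Theorem \ref{JUMP}. The notation of this section is local to it. The problem reduces to the study of a Brownian bridge which is rewarded for having large kurtosis. The best strategy will be to remain small, except for one bump. This bump is the instanton familiar from the quartic oscillator \cite{BW}.

\medskip\noindent\emph{Step 1. Conditioning on the second coordinate.}
Set $\s=\sqrt\ve$ and $T=1/\s$. Write the second coordinate of $\om$ as $\s b$, and let $\PP$ be the law under which $b$ is a standard Brownian bridge. With inner products in $L^2[0,1]$, set
$$
m_j=\int_0^1b_t^jdt,\qquad g=1+\alpha\s b,\qquad g^\perp=g-\frac{\<g,b^2\>}{m_4}b^2.
$$
Set also
\begin{equation}\label{DEL}
\Delta=\|g^\perp\|^2=1+2\alpha\s m_1+\alpha^2\s^2m_2-\frac{(m_2+\alpha\s m_3)^2}{m_4}.
\end{equation}
Given $b$, the other two coordinates of the diffusion are the Wiener integrals $\s\int g\,dB$ and $\s^3\int b^2dB$, for an independent Brownian motion $B$. Evaluating their Gaussian density at $(1,0)$ gives
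\begin{equation}\label{PW}
p(\ve,x,y)=(2\pi)^{-3/2}\s^{-5}e^{-1/(2\ve)}\,\E(W),\qquad W=(m_4\Delta)^{-1/2}e^{-T^2(\Delta^{-1}-1)/2}.
\end{equation}
Under $\mexy$, the law of $b$ is $\Q=W\PP/\E(W)$. Given $b$, the other coordinates may be realized as
\begin{equation}\label{COND}
\begin{aligned}
\om^{(1)}_t&=\Delta^{-1}\<g1_{[0,t]},g^\perp\>+\s\int_0^1\Pi(g1_{[0,t]})\,dB,\\
\om^{(3)}_t&=\s^2\Delta^{-1}\<b^21_{[0,t]},g^\perp\>+\s^3\int_0^1\Pi(b^21_{[0,t]})\,dB,
\end{aligned}
\end{equation}
where $\Pi$ is the projection onto the orthogonal complement of $g$ and $b^2$.

Set $\psi(s)=b_{\s s}$ for $s\in[0,T]$, and
$$
A=\int_0^T\psi^2=Tm_2,\qquad D=\int_0^T\psi^4=Tm_4.
$$
Note that $m_1^2\le m_2$ and $m_3^2\le m_2m_4$. So, uniformly for $(A,D)$ in compact subsets of $(0,\infty)^2$,
\begin{equation}\label{WAD}
\Delta=1-\s A^2/D+O(\s^{3/2}),\qquad W=\exp\{-TA^2/(2D)+O(T^{1/2})\}.
\end{equation}

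\medskip\noindent\emph{Step 2. A joint bound for $A$ and $D$.}
For $r>0$, define a probability measure by
\begin{equation}\label{OU}
\frac{d\PP_r}{d\PP}=\Big(\frac{\sinh rT}{rT}\Big)^{1/2}e^{-Tr^2A/2}.
\end{equation}
Under $\PP_r$, the process $\sqrt T\psi$ is an Ornstein--Uhlenbeck bridge of rate $r$. The squared Cameron--Martin norm for $\psi$ is $T\cE_r(\varphi)$, where $\cE_r(\varphi)=\int(\dot\varphi^2+r^2\varphi^2)$ and $\varphi\in H_0^1[0,T]$. We extend such functions by $0$ to $\R$. Also $\E_r(\psi(s)^2)\le1/(2rT)$, so $\E_r(D)\le1/(Tr^2)$.

We use the sharp Sobolev inequality on the line,
\begin{equation}\label{SOB}
\cE_r(\varphi)\ge\frac4{\sqrt3}r^{3/2}\|\varphi\|_4^2.
\end{equation}
Its extremals are the multiples of translates of $1/\cosh(rs)$, and normalized minimizing sequences are relatively compact in $H^1(\R)$ up to translation \cite{Nagy,Li}. By \eqref{OU}, \eqref{SOB} and Gaussian concentration \cite{L} for the norm $\|\psi\|_4$ under $\PP_r$, we obtain
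\begin{equation}\label{AD}
\PP(A\le A_0,\,D\ge D_0)\le\Big(\frac{rT}{\sinh rT}\Big)^{1/2}\exp\Big\{\frac{Tr^2A_0}2-\frac{2Tr^{3/2}}{\sqrt3}\big(D_0^{1/4}-(Tr^2)^{-1/4}\big)_+^2\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3. Reduction to a compact set.}
We show that, for every $L$, there is a compact set in $(0,\infty)^2$ whose complement, as a range for $(A,D)$, contributes at most $e^{-LT}$ to $\E(W)$ for large $T$.

Fix a small $\delta>0$. The structure is complete, $\cL$ is symmetric for Lebesgue measure, and $\g$ is uniquely minimal. So, by \eqref{BNB}, the event $\s\|b\|_\infty\ge\delta$ contributes at most $e^{-cT^2}$, for some $c>0$. Off this event we have $A\le\delta^2T^3$ and, by \eqref{DEL},
$$
1-\Delta\ge\s A^2/(2D)-C\s^{3/2}A^{1/2},
$$
where $C$ does not depend on $\delta$. Use the inequalities $\Delta^{-1/2}\le e^{(\Delta^{-1}-1)/2}$, $\Delta^{-1}-1\ge1-\Delta$ and $m_4\ge m_2^2$ to deduce that, for $T\ge2$,
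\begin{equation}\label{WUP}
W\le m_2^{-1}\exp\{-TA^2/(8D)+C(TA)^{1/2}\}.
\end{equation}

Consider the range $A\in[a,2a]$, with $1\le a\le\delta^2T^3$. There $m_2^{-1}\le T$ and $(TA)^{1/2}\le2\delta^{1/3}Ta^{1/3}$. If $D\le a^{5/3}$, then $A^2/D\ge a^{1/3}$. On the other hand, \eqref{AD} with $r=a^{-1/3}/100$ gives
$$
\PP(A\le2a,\,D\ge a^{5/3})\le\exp\{-10^{-4}Ta^{1/3}\}
$$
for large $T$, uniformly in $a$. For $\delta$ small, the range therefore contributes at most $2Te^{-c'Ta^{1/3}}$, with $c'>0$ independent of $a$. Summing over $a=2^ja_0$ disposes of $\{A\ge a_0\}$, for large $a_0$.

On $\{A\le a_0\}$, the term $C(TA)^{1/2}$ in \eqref{WUP} is $o(T)$. Also $m_2^{-1}\in L^2(\PP)$. By the Cauchy--Schwarz inequality, three observations finish this step, on taking $n$ large.
\begin{itemize}
\item $\PP(A\le1/n)\le e^{-Tn/8+o(T)}$, by \eqref{AD} with $r=n/2$ and $D_0=0$.
\item $\PP(A\le a_0,D\ge n)\le e^{T(a_0/2-\sqrt n)+o(T)}$, by \eqref{AD} with $r=1$.
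\item If $A\ge1/n$ and $D\le n^{-3}$, then $A^2/D\ge n$ in \eqref{WUP}.
\end{itemize}

\medskip\noindent\emph{Step 4. The upper bound.}
Given $(A_0,D_0)\in(0,\infty)^2$, choose $r$ so that $D_0=64/(3r^5)$. Let $\rho>0$. By \eqref{WAD} and \eqref{AD}, a sufficiently small neighbourhood of $(A_0,D_0)$ contributes at most $e^{-T(I-\rho)}$ to $\E(W)$ for large $T$, where
$$
I=\frac{A_0^2}{2D_0}+\frac r2-\frac{r^2A_0}2+\frac2{\sqrt3}r^{3/2}D_0^{1/2}=\frac{(A_0-r^2D_0/2)^2}{2D_0}+\frac r2+\frac8{3r}.
$$
The minimum of $I$ is $r_*=4/\sqrt3$. It is attained only at
$$
r=r_*,\qquad A_0=A_*=\sqrt3/2,\qquad D_0=D_*=3\sqrt3/16.
$$
Set $\cN_\rho=\{|A-A_*|+|D-D_*|\le\rho\}$. Together with Step 3, a finite covering gives
\begin{equation}\label{UPP}
\limsup_{T\to\infty}T^{-1}\log\E(W)\le-r_*,\qquad\limsup_{T\to\infty}T^{-1}\log\E(W1_{\cN_\rho^c})<-r_*.
\end{equation}
Write $\PP_*=\PP_{r_*}$ and $\cE=\cE_{r_*}$. Since $A_*^2/(2D_*)=r_*/2$ and $r_*^2A_*/2=r_*$, we obtain from \eqref{WAD} and \eqref{OU} that
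\begin{equation}\label{FLAT}
W\,d\PP=e^{O(\rho T)+o(T)}\,d\PP_*\qquad\text{on }\cN_\rho.
\end{equation}

\medskip\noindent\emph{Step 5. The lower bound and the shape of $b$.}
Let $\cG$ be the symmetric set of paths $f$ on $[0,T]$ whose positive and negative parts $f_\pm$ satisfy
$$
\|f_\pm\|_\infty\le\rho_T,\qquad\sup_{s\le T}\Big|\int_0^sf_\pm^2-\frac s{4r_*T}\Big|\le\rho_T.
$$
The Ornstein--Uhlenbeck bridge has maximum of order $\sqrt{\log T}$. It differs from the stationary process by terms which decay exponentially away from the endpoints. So, by the ergodic theorem, we can choose $\rho_T\to0$ such that $\PP_*(\psi\in\cG)\to1$. Note that $\|f\|_2=O(1)$ and $\|f\|_4=o(1)$ on $\cG$.

Define
$$
\varphi_*(s)=\frac{\sqrt3}{2\cosh(r_*s)}.
$$
Then $\|\varphi_*\|_4^4=D_*$ and $\cE(\varphi_*)=2r_*$, so equality holds in \eqref{SOB}. Also $\|\varphi_*\|_2^2+1/(2r_*)=A_*$.

Suppose that $\psi=f+\varphi$, with $f\in\cG$ and $\varphi\in H^1_0[0,T]$, and that $\varphi=\pm\varphi_*(\cdot-s_0)+o(1)$ in $H^1(\R)$. Since $\varphi_*$ is integrable, $\int|f\varphi|=o(1)$. Hence $(A,D)=(A_*,D_*)+o(1)$ and, uniformly in $s$,
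\begin{equation}\label{SHAPE}
\psi(s)=\pm\varphi_*(s-s_0)+o(1),\qquad\int_0^s\psi^2=\frac s{2r_*T}+\frac{3\sqrt3}{16}\big(1+\tanh r_*(s-s_0)\big)+o(1).
\end{equation}

Take first for $\varphi$ a cut-off of $\varphi_*(\cdot-T/2)$. Then $\cG+\varphi\subseteq\cN_\rho$ for large $T$. The Cameron--Martin formula and the symmetry of $\cG$ give
$$
\PP_*(\cG+\varphi)\ge e^{-T\cE(\varphi)/2}\,\PP_*(\cG)=e^{-Tr_*+o(T)}.
$$
Combine this with \eqref{UPP} and \eqref{FLAT}, and let $\rho\to0$, to obtain $\E(W)=e^{-Tr_*+o(T)}$. By \eqref{PW}, this is the claimed estimate for the heat kernel. Moreover, $\Q(\cN_\rho)\to1$ for every $\rho>0$.

Next, for $\eta>0$, Borell's inequality gives
$$
\PP_*\big(\psi\notin\cG+\{\cE\le2r_*+2\eta\}\big)\le e^{-T(r_*+\eta)}.
$$
By \eqref{FLAT}, with $\rho$ much smaller than $\eta$, the same event has $\Q$-probability tending to $0$. So, with $\Q$-probability tending to $1$, we have $\psi=f+\varphi$, where
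$$
f\in\cG,\qquad\cE(\varphi)\le2r_*+o(1),\qquad\|\varphi\|_4^4=D_*+o(1).
$$
Compactness of minimizing sequences in \eqref{SOB} forces $\varphi=\pm\varphi_*(\cdot-s_0)+o(1)$ in $H^1(\R)$, for some $s_0$. Thus \eqref{SHAPE} holds in $\Q$-probability. Since $\varphi_*$ has a strict maximum, we may take $s_0=TU$, and the sign is $\varsigma$. This gives the second coordinate in Theorem \ref{JUMP}.

\medskip\noindent\emph{Step 6. The other coordinates.}
All error terms here are uniform in $t$, in probability. By \eqref{WAD} and \eqref{SHAPE}, and since $A_*/D_*=8/3$,
\begin{align*}
\Delta^{-1}\<g1_{[0,t]},g^\perp\>&=t+\s\frac AD\Big(tA-\int_0^{tT}\psi^2\Big)+o(\s)\\
&=t+\s\sqrt3\Big(t-\frac{1+\tanh\xi_t}2\Big)+o(\s).
\end{align*}
The range of $1-\Pi$ has the orthonormal basis $g^\perp/\|g^\perp\|$, $b^2/\|b^2\|$. Both $g$ and the first basis vector tend to $1$ in $L^2$. The second has $L^1$-norm $m_2/\sqrt{m_4}\to0$. So the first Wiener integral in \eqref{COND} is $B_t-tB_1+o(1)$, and $B$ is independent of $b$. The second line of \eqref{COND} gives $\om^{(3)}=o(\s)$.

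\medskip\noindent\emph{Step 7. The position of the jump.}
Given the unordered collection of its excursions from $0$, a Brownian bridge runs through them in the order of independent uniform marks $V_j$, see \cite[Chapter 4]{P}. The weight $W$ depends only on $m_1,\dots,m_4$, and hence only on this collection. So the same description holds under $\Q$.

Let $l_j$ be the lengths of the excursions, and let $j_*$ label the one containing $U$. Then $V_{j_*}$ is uniform, and
$$
\Big|U-\sum_jl_j1_{\{V_j<V_{j_*}\}}\Big|\le l_{j_*}.
$$
Given the collection and $V_{j_*}$, the sum has mean $(1-l_{j_*})V_{j_*}$ and variance at most $\max_jl_j$. It remains to show that $\max_jl_j\to0$ in $\Q$-probability.

Fix $\eta>0$. Any subinterval of $[0,T]$ of length $\eta T$ contains an interval of length $\eta T/4$ at distance at least $\eta T/4$ from $s_0$. On that interval, $\varphi$ has $L^2$-norm $o(1)$, while both $f_+$ and $f_-$ have $L^2$-norm bounded below. So $\psi=f+\varphi$ changes sign there. Hence $\max_jl_j<\eta$ with probability tending to $1$, and the proof is complete.\qed

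\end{document}
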